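\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{parskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\bydef}{\stackrel{\mathrm{def}}{=}}

\title{Proving existence of infinitely many monopoles of every charge in the Yang--Mills--Higgs equations with positive coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this article, we prove that the $SU(2)$ Yang--Mills--Higgs equations on $\R^3$ have infinitely many smooth finite energy solutions of every magnetic charge, for every positive value of the Higgs coupling $\lambda$. This extends to $\lambda>0$ a theorem obtained by Taubes in 1985 for $\lambda=0$. To our knowledge, no solution of charge $|k|\ge2$ had been proven to exist for any $\lambda>0$. We also obtain solutions without continuous symmetry: an icosahedral one for every $\lambda>0$, and Platonic ones of charges $3,4,5,7$ for small $\lambda$. Our starting point is the treatment of symmetric localized solutions by Blanco and Cadiot. We distinguish three cases, according to how much of the degeneracy of the problem the symmetry removes. The first is treated by a Newton--Kantorovich argument with unfolding parameters, and the other two by minimization. No computer assistance is used.
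\end{abstract}

\section{Introduction}
In this paper, we study localized solutions of the $SU(2)$ Yang--Mills--Higgs equations. We identify $\mathfrak{su}(2)$ with $\R^3$ and its cross product. The unknown is a \emph{configuration} $c=(A_1,A_2,A_3,\Phi)$ of four maps $\R^3\to\R^3$, and the equations are
\begin{equation}\label{ymh}
\sum_i D_iF_{ij}=\Phi\times D_j\Phi,\qquad \sum_iD_iD_i\Phi=\frac\lambda2(|\Phi|^2-1)\Phi,
\end{equation}
where $D_i\bydef\partial_i+A_i\times$, $F_{ij}\bydef\partial_iA_j-\partial_jA_i+A_i\times A_j$ and $\lambda\ge0$. They are the Euler--Lagrange equations of
\[
E_\lambda(c)\bydef\int\frac12\sum_{i<j}|F_{ij}|^2+\frac12\sum_i|D_i\Phi|^2+\frac\lambda8(1-|\Phi|^2)^2 .
\]
By a \emph{solution}, we mean a smooth solution on $\R^3$ with finite energy and $|\Phi|\to1$ at infinity. Its \emph{charge} $k\in\Z$ is the degree of $\hat\Phi\bydef\Phi/|\Phi|$ on large spheres. Replacing $\Phi$ by $-\Phi$ reverses the charge.

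The case $\lambda=0$ is well understood. The minimizers of charge $k\ge1$ solve the first order Bogomolny equations, and exist for all $k$ \cite{JT}. They form a manifold \cite{T83,AH} which can be described by rational maps \cite{Jarvis}, and which contains monopoles with Platonic symmetries \cite{HMM,HS,HMS}. In \cite{T85}, Taubes proved by min-max methods that every charge also carries solutions of arbitrarily large energy.

For $\lambda>0$, which is the original model of 't~Hooft and Polyakov \cite{tH,Pol}, there is no first order reduction. A spherically symmetric solution of charge one was constructed in \cite{TFS}, but spherical symmetry is impossible when $|k|\ge2$ \cite{WG}. In \cite{ST}, the authors obtained a nontrivial solution of charge zero. Beyond these charges, the evidence we know of is numerical. Axially symmetric solutions of higher charge were computed in \cite{KKT}. In \cite{KKS}, the authors computed monopole--antimonopole chains and vortex rings, labelled by two winding numbers $(n,m)$. This leaves two questions for $\lambda>0$. Does every charge carry a solution? Does it carry infinitely many?

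We answer both questions positively. More specifically, we prove the following.
\begin{itemize}
\item A Bogomolny monopole which is isolated by a finite symmetry group persists for small $\lambda>0$. This covers every charge, as well as the Platonic monopoles of charges $3,4,5,7$ (Theorem \ref{th:small}).
\item For every $\lambda>0$, there is an icosahedral solution with no continuous symmetry (Theorem \ref{th:ico}).
\item For every $\lambda>0$ and all $n,m\ge1$, there is an axially symmetric solution with winding numbers $(n,m)$. As a consequence, \emph{every charge carries solutions of arbitrarily large energy} (Theorem \ref{th:main}).
\end{itemize}

Our approach is motivated by \cite{BC}, where Blanco and Cadiot prove the existence of dihedral patterns in the Swift--Hohenberg equation. They run a Newton--Kantorovich argument in a space of symmetric functions obtained by averaging over the group. The group is used to isolate the solution, and any remaining kernel is absorbed by an unfolding parameter which is afterwards shown to vanish. Section \ref{sec:NK} transposes this scheme to \eqref{ymh}, where the remaining kernel is infinite dimensional and $\lambda>0$ is a singular perturbation. For large $\lambda$ we have no approximate solution. We then keep the symmetric spaces and the averaging, which in this variational form is Palais' principle \cite{Palais}, and we replace the contraction by a minimization. In the axial case, we use the ansatz of \cite{RR,KKS} and concentration-compactness \cite{Lions}. The use of an attractive force to recover compactness goes back to Taubes \cite{T85}. The new point is that \emph{any} two nontrivial axial minimizers with the same $n$ attract each other, including neutral ones (Section \ref{sec:bind}).

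\subsection{Notations and quoted results}
Greek indices run from $1$ to $4$, with $c_4\bydef\Phi$ and $\partial_4\bydef0$. Thus $D_4=\Phi\times$, $F_{i4}=D_i\Phi$, and we set $|F|^2\bydef\sum_{\mu<\nu}|F_{\mu\nu}|^2$. We write $F_A$ for the spatial part of $F$, and $F^\pm$ for the self-dual and anti-self-dual parts of $F$. A \emph{Bogomolny monopole} is a solution with $\lambda=0$ and $F^+=0$. The $L^2$ inner product is $(\cdot,\cdot)_2$. We fix a smooth nondecreasing function $\kappa$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$.

On a ball, $E_\lambda$ is a continuous polynomial on $H^1$. A \emph{weak solution} is a configuration in $H^1_\loc$ which is critical for compactly supported variations. A \emph{gauge transformation} is an $H^2_\loc$, hence continuous, map $s$ into $SO(3)$. Writing $[v]$ for the matrix of $v\times$, the relation $c'=s\cdot c$ means
\begin{equation}\label{gauge}
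\partial_\mu s=s[c_\mu]-[c'_\mu]s .
\end{equation}
It preserves the energy, weak solutions and the charge. By \eqref{gauge}, local $H^1$ bounds on $A$ and $A'$ give local $H^2$ bounds on $s$, and $s$ is smooth if $A$ and $A'$ are. A smooth configuration can be put in \emph{radial gauge}, $\sum_ix_iA_i=0$, by parallel transport from the origin. A gauge transformation between two such configurations is constant.

We use the following published results.

\textbf{(U)} \cite{U,W}. On a ball $B\subset\R^3$, a connection $A\in H^1(B)$ with $\|F_A\|_{L^{3/2}(B)}$ below a universal constant is gauge equivalent to a divergence free one with $\|A\|_{H^1(B)}\le C_B\|F_A\|_{L^2(B)}$. A sequence of connections in $H^1(B)$ (respectively $H^1_\loc(\R^3)$) with bounded $\|F_A\|_2$ has a subsequence which, after gauge transformations, converges weakly in that space.

\textbf{(D)} \cite[Chapter IV]{JT}. If $\lambda>0$, a smooth finite energy solution of \eqref{ymh} on $\R^3$ satisfies, for some $C,\gamma>0$,
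\[
\big|1-|\Phi|\big|+|D\Phi|+|\Phi\times F|\le Ce^{-\gamma|x|},\qquad |F|\le C(1+|x|)^{-2}.
\]
A Bogomolny monopole satisfies the second estimate, and $0\le1-|\Phi|\le C(1+|x|)^{-1}$. In both cases,
\begin{equation}\label{charge}
4\pi k=-\lim_{R\to\infty}\int_{|x|=R}\hat\Phi\cdot F_A=\frac12\int|F^-|^2-|F^+|^2 .
\end{equation}

\textbf{(M)} \cite{T83,AH}. At a Bogomolny monopole, set $(\dd\xi)_\mu\bydef D_\mu\xi$, $(\dd v)_{\mu\nu}\bydef D_\mu v_\nu-D_\nu v_\mu$, $\dd^*v\bydef-\sum_\mu D_\mu v_\mu$ and $\zeta\bydef\dd\Phi$. The gauge classes of Bogomolny monopoles of charge $k\ge1$ form a smooth manifold $N_k$ on which rotations act smoothly. Its tangent space is naturally identified with $\{v\in L^2:(\dd v)^+=0,\ \dd^*v=0\}/\R\zeta$.

\textbf{(J)} \cite{Jarvis}, see also \cite{HMS}. There is a bijection, commuting with rotations about the origin, between $N_k$ and the set of rational maps $S^2\to S^2$ of degree $k$ modulo rotations of the target.

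In Section \ref{sec:sym}, we introduce the classes of symmetric configurations. Section \ref{sec:cases} gives an existence theorem in each of the three cases. Two of these theorems depend on a bound, and both bounds are established in Section \ref{sec:bounds}. The final results are in Section \ref{sec:results}, and two regularity proofs are left to the appendix.

\section{Symmetric configurations}\label{sec:sym}
Let $\G\subset SO(3)$ be a finite group, $\rho:\G\to SO(3)$ a homomorphism, and $\Omega$ either $\R^3$ or a ball $B_R$ centered at $0$. For $g\in\G$, we denote by $g^*c$ the pullback of the one-form $A$ and of the function $\Phi$.

\begin{definition}
A configuration $c\in H^1_\loc(\Omega)$ is \emph{$\rho$-symmetric} if for each $g\in\G$ there is a gauge transformation $h_g$ with $g^*c=h_g\cdot c$ and $h_g(0)=\rho(g)$. It is \emph{$\rho$-equivariant} if $h_g\equiv\rho(g)$. A variation $v$ of $c$ is \emph{invariant} if $T_gv\bydef h_g^{-1}g^*v$ equals $v$ for all $g$.
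\end{definition}

If $v$ is invariant, then $c+v$ is $\rho$-symmetric with the same $h_g$.

\begin{lemma}\label{lem:avg}
If $c$ is $\rho$-symmetric and $E_\lambda'(c)v=0$ for all invariant $v\in H^1$ with compact support, then $c$ is a weak solution.
\end{lemma}
\begin{proof}
If $s\cdot c=c$, then $\operatorname{tr}s$ is constant by \eqref{gauge}, so $s(0)=I_3$ forces $s\equiv I_3$. Hence $h_g$ is unique. It follows that $h_{gg'}=(h_g\circ g')h_{g'}$ and $T_{g'}T_g=T_{gg'}$. For any $v$, the average $\bar v\bydef\frac1{|\G|}\sum_gT_gv$ is therefore invariant. Since $h_g\cdot(c+T_gv)=g^*(c+v)$, we have $E_\lambda'(c)T_gv=E_\lambda'(c)v$. Thus $E_\lambda'(c)v=E_\lambda'(c)\bar v=0$.
\end{proof}

\begin{lemma}\label{lem:reg}
Let $\lambda>0$, and let $c$ be a weak solution on $\Omega$ with energy at most $E_*$. There is a gauge transformation $s$ with $s(0)=I_3$ such that $s\cdot c$ is smooth and in radial gauge. If $B_{R'+1}\subset\Omega$, then $\|s\cdot c\|_{C^l(B_{R'})}\le C(l,R',E_*,\lambda)$ for all $l$. If $c$ is $\rho$-symmetric, then $s\cdot c$ is $\rho$-equivariant.
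\end{lemma}
\begin{proof}
See Appendix \ref{app:reg}.
\end{proof}

\subsection{From axial symmetry to the half-plane}\label{sec:half}
Fix $\lambda>0$ and an integer $n\ge1$. In the axial case, constants may depend on both. Let $(r,\theta,z)$ be cylindrical coordinates, and $\Pi\bydef\{(r,z):r>0\}$ with the measure $dr\,dz$. We identify the plane $e_3^\perp$ of the Lie algebra with $\mathbb C$, so that $e_3\times$ is multiplication by $i$. Away from the axis, consider
\begin{equation}\label{ansatz}
A=-(a_r\,dr+a_z\,dz)\,e_3+\psi\,d\theta,\qquad\Phi=\phi,
\end{equation}
where $a:\Pi\to\R^2$ and $\phi,\psi:\Pi\to\mathbb C$. Write $u=(a,\phi,\psi)$, $D=\nabla-ia$ and $f\bydef\partial_ra_z-\partial_za_r$. The components of $F$ in an orthonormal frame are $-fe_3$, $r^{-1}D\psi$, $D\phi$ and $r^{-1}\im(\bar\psi\phi)e_3$. Hence $E_\lambda=\pi I(u)$, where $I(u)\bydef\int_\Pi e$ and
\[
e\bydef rf^2+r|D\phi|^2+\frac{\lambda r}4(1-|\phi|^2)^2+\frac1r|D\psi|^2+\frac1r\big(\im\bar\psi\phi\big)^2 .
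\]
We set $\tilde e\bydef e+r^{-3}(n-|\psi|)^2$ and
\[
\X\bydef\Big\{u\in H^1_\loc(\Pi):\ |\phi|\le1,\ |\psi|\le n,\ \int_\Pi\tilde e<\infty\Big\}.
\]
The last term of $\tilde e$ encodes the condition $|\psi|=n$ on the axis. Hardy's inequality $\int_0^\infty r^{-3}b^2\le\int_0^\infty r^{-1}(b')^2$, valid when $b(0)=0$, gives $\int\tilde e\le2I(u)$ on $\X$.

The second winding number counts the zeros of a field which interpolates between $\psi^2/n^2$ near the axis and $\phi^2$ away from it. Define
\[
W\bydef(1-\kappa(r))\frac{\psi^2}{n^2}+\kappa(r)\phi^2,\qquad DW\bydef(\nabla-2ia)W,\qquad\sigma\bydef\im(\overline W DW),
\]
\begin{equation}\label{omega}
\omega\bydef\im(\overline{D_rW}D_zW)+(1-|W|^2)f=\tfrac12\operatorname{curl}(\sigma+2a).
\end{equation}
We claim that
\begin{equation}\label{Wbound}
|DW|^2+(1-|W|)^2+|\omega|\le C\min(r,r^{-1})\,\tilde e .
\end{equation}
For $r\le1$, this follows from $|DW|\le C|D\psi|$ and $1-|W|\le C(n-|\psi|)$. For $r\ge2$, it follows from $|DW|\le2|D\phi|$ and $1-|W|=1-|\phi|^2$. For $1\le r\le2$, we also use
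\[
|\psi^2/n^2-\phi^2|\le C\big(n-|\psi|+1-|\phi|+|\im\bar\psi\phi|\big),
\]
which holds because $|z_1^2-z_2^2|=2|\im\bar z_1z_2|$ for complex numbers of modulus one. We may therefore define
\[
m(u)\bydef\frac1\pi\int_\Pi\omega,\qquad M(t)\bydef\frac1\pi\int_{\Pi\cap\{z<t\}}\omega,\qquad\varepsilon(t)\bydef\int_0^\infty\tilde e(r,t)\,dr .
\]
These quantities are invariant under the gauge changes $(a+\nabla b,e^{ib}\phi,e^{ib}\psi)$, $b\in H^2_\loc(\Pi)$. By \eqref{omega}, $m(u)$ does not change when $u$ is modified on a compact subset of $\Pi$.

\begin{lemma}\label{lem:wind}
Let $u\in\X$. Then $m(u)\in\Z$, and $\operatorname{dist}(M(t),\Z)\le C\varepsilon(t)$ for almost every $t$. If $f$ and $D\phi$ belong to $L^1(\Pi)$, then $m(u)=\frac1\pi\int_\Pi f$.
\end{lemma}
\begin{proof}
For a full horizontal or vertical line $\Gamma$ of $\Pi$, set $\tau(\Gamma)\bydef\int_\Gamma\min(r,r^{-1})\tilde e$. On almost every $\Gamma$, the field $W$ is locally $H^1$, and \eqref{Wbound} gives $\sup_\Gamma(1-|W|)^2\le C\tau(\Gamma)$. Let $Q$ be a rectangle bounded by four such lines with small $\tau$, so that $|W|\ge\frac12$ on $\partial Q$. There, $\sigma+2a=\nabla\arg W+(1-|W|^{-2})\sigma$. Stokes' formula, which holds for almost every $Q$, and \eqref{Wbound} give
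\[
\Big|\frac1\pi\int_Q\omega-\deg(W,\partial Q)\Big|\le C\sum_\Gamma\tau(\Gamma).
\]
Since $\tilde e\in L^1$, we can send the sides to $r=0$, $r=\infty$ and $z=-\infty$ along sequences with $\tau\to0$. This proves the estimate on $M(t)$ when $\varepsilon(t)$ is small, and otherwise it is trivial. Letting $t\to\infty$ with $\varepsilon(t)\to0$, we get $m(u)\in\Z$.

For the last claim, $\int_Q(\omega-f)=\frac12\oint_{\partial Q}\sigma$ and $|\sigma|\le|DW|$. For a fixed height of $Q$, the contributions of the vertical sides tend to zero by \eqref{Wbound} and Cauchy--Schwarz. The side $z=t$ contributes at most $C\varepsilon(t)^{1/2}+\int|D\phi|(r,t)\,dr$, which tends to zero along sequences $t\to\pm\infty$.
\end{proof}

\begin{lemma}\label{lem:Im}
For $m\in\Z$, the number $I_m\bydef\inf\{I(u):u\in\X,\ m(u)=m\}$ satisfies $|m|/C\le I_m<\infty$. Moreover, $I_0=0$ is attained.
\end{lemma}
\begin{proof}
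The lower bound follows from \eqref{Wbound}, and $u=(0,1,n)$ has zero energy. Let $\vartheta\in(0,\pi)$ be the angle from the negative $z$-axis. With $\kappa=\kappa(|x|)$, take
\[
a=m\kappa\nabla\vartheta,\qquad\phi=\kappa e^{im\vartheta},\qquad\psi=n\big(1+i\kappa e^{im\vartheta}\sin m\vartheta\big).
\]
Then $0\le n-|\psi|\le Cr^2|x|^{-2}$, $|D\psi|\le Cr|x|^{-2}$ and $|\im\bar\psi\phi|\le Cr$, and these three quantities vanish for $|x|\le1$. For $|x|\ge2$, we have $f=D\phi=\im\bar\psi\phi=0$ and $|\phi|=1$. Hence $u\in\X$. Since $\int f=\pi m$, Lemma \ref{lem:wind} gives $m(u)=m$.
\end{proof}

\begin{lemma}\label{lem:axis}
Suppose that $u$ attains $I_m$. Then, in a suitable gauge, $u$ is a smooth critical point of $I$ on $\Pi$. Moreover, \eqref{ansatz} is gauge equivalent away from the axis to a solution of \eqref{ymh} on all of $\R^3$.
\end{lemma}
\begin{proof}
See Appendix \ref{app:axis}.
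\end{proof}
We call such a solution \emph{axially symmetric with winding numbers $(n,m)$}.

\section{Three cases and the corresponding existence theorems}\label{sec:cases}

\subsection{When $\G$ isolates a Bogomolny monopole}\label{sec:NK}
Let $c^0=(A^0,\Phi^0)$ be a $\rho$-equivariant Bogomolny monopole of charge $k\ge1$, with curvature $F^0$. Here $D_\mu$, $\dd$, $\dd^*$ and $\zeta$ refer to $c^0$, and constants do not depend on $\lambda$. Following \cite{T83}, let $H$ be the completion of $C_c^\infty$ for the norm $\|v\|_H^2\bydef\sum_\mu\|D_\mu v\|_2^2$. Componentwise, we have
\begin{equation}\label{bracket}
\|v\|_6\le C\|v\|_H,\qquad\|v\times w\|_2\le C\|v\|_H\|w\|_H .
\end{equation}
The first bound follows from the inequalities of Kato and Sobolev. For the second, outside a large ball, the part $v^\perp$ of $v$ orthogonal to $\Phi^0$ is controlled in $L^2\cap L^6\subset L^3$, and $|v\times w|\le|v^\perp||w|+|v||w^\perp|$.

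The curvature of $c^0+w$ is $F^0+\dd w+w\wedge w$, where $(w\wedge w)_{\mu\nu}\bydef w_\mu\times w_\nu$. The last integrand in \eqref{charge} is a divergence. Its integral is therefore the same for $c^0+w$ as for $c^0$ when $w\in C_c^\infty$, and by \eqref{bracket} when $w\in H$. Consequently,
\begin{equation}\label{bog}
\tfrac12\|F^0+\dd w+w\wedge w\|_2^2=4\pi k+\|(\dd w+w\wedge w)^+\|_2^2\qquad\text{for all }w\in H.
\end{equation}
Let $H_\G$ be the space of invariant elements of $H$. Fix a ball $B$ on which $\zeta\not\equiv0$, and let $\ell(v)\bydef\int_B\sum_\mu\zeta_\mu\cdot v_\mu$. The bound required in this case is
\begin{equation}\label{coer}
2\|(\dd v)^+\|_2^2+\|\dd^*v\|_2^2+\ell(v)^2\ge\alpha\|v\|_H^2\qquad\text{for all }v\in H_\G,
\end{equation}
for some $\alpha\in(0,1]$.

\subsubsection{Construction of $w_0$ and of the unfolded problem}
The monopole $c^0$ has infinite energy when $\lambda>0$, so we correct its tail. For small $\lambda$, let
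\[
\Phi_\lambda\bydef\Phi^0+\kappa(\sqrt\lambda|x|)(\hat\Phi^0-\Phi^0),\qquad w_0\bydef(0,0,0,\Phi_\lambda-\Phi^0)\in H_\G .
\]
By (D), $|D_\mu w_0|\le C|x|^{-2}$, and $w_0=0$ for $|x|\le\lambda^{-1/2}$. Also, $0\le1-|\Phi_\lambda|^2\le C(1+|x|)^{-1}$, and $|\Phi_\lambda|=1$ for $|x|\ge2\lambda^{-1/2}$. Hence
\begin{equation}\label{res}
\|w_0\|_H+\sqrt\lambda\,\big\|1-|\Phi_\lambda|^2\big\|_2\le C\lambda^{1/4}.
\end{equation}
We work in the Hilbert space $X_\lambda\bydef\{v\in H_\G:v_4\in L^2\}$, with $\|v\|_\lambda^2\bydef\|v\|_H^2+\lambda\|\Phi_\lambda\cdot v_4\|_2^2$. Outside a fixed ball, $|v_4|\le C(|\Phi^0\times v_4|+|\Phi_\lambda\cdot v_4|)$. Thus $\sqrt\lambda\|v_4\|_2\le C\|v\|_\lambda$, and
\begin{equation}\label{L4}
\sqrt\lambda\|v_4\|_4^2\le\sqrt\lambda\|v_4\|_2^{1/2}\|v_4\|_6^{3/2}\le C\|v\|_\lambda^2 .
\end{equation}
The symmetry does not remove the gauge directions $\dd\xi$, nor $\zeta$. To absorb them, we write $w\bydef w_0+v$ and define
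\[
J(v)\bydef E_\lambda(c^0+w)-4\pi k+\tfrac12\|\dd^*w\|_2^2+\tfrac12\ell(w)^2 .
\]
With the unfolding parameters $\eta\bydef\dd^*w\in L^2$ and $\beta\bydef\ell(w)\in\R$, the equation $J'(v)=0$ reads
\begin{equation}\label{unfold}
E_\lambda'(c^0+w)y+(\eta,\dd^*y)_2+\beta\ell(y)=0\qquad\text{for all }y\in X_\lambda .
\end{equation}

\begin{lemma}\label{lem:unfold}
Assume \eqref{coer}. There is $\delta>0$, independent of $\lambda$, such that \eqref{unfold} and $\|w\|_H\le\delta$ imply $\eta=0$ and $\beta=0$.
\end{lemma}
\begin{proof}
Let $L^2_\G$ be the space of $\xi\in L^2(\R^3;\R^3)$ with $\xi\circ g=\rho(g)\xi$ for all $g$. It contains $\eta$. For $\xi\in C_c^\infty\cap L^2_\G$, define $\Lambda\xi\bydef(\dd^*\dd\xi,\ell(\dd\xi))\in L^2_\G\times\R$. Since $\dd\dd\xi=F^0\times\xi$ is anti-self-dual, \eqref{coer} gives
\[
\|F^0\times\xi\|_2\le C\|\dd\xi\|_H\le C\|\Lambda\xi\| .
\]
We claim that $\Lambda$ has dense range. First, $\dd^*\dd\Phi^0=0$, so $\xi_R\bydef(1-\kappa(|x|/R))\Phi^0$ satisfies $\|\dd^*\dd\xi_R\|_2\le CR^{-1/2}$. Thus $\Lambda\xi_R\to(0,\ell(\zeta))\ne0$. Next, suppose that $\eta'\in L^2_\G$ is orthogonal to all the $\dd^*\dd\xi$. By averaging, the same holds for every $\xi\in C_c^\infty$, so $\dd^*\dd\eta'=0$. Then $|\eta'|^2$ is subharmonic and integrable, hence zero. This proves the claim.

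Now take $y=\dd\xi+w\times\xi$ in \eqref{unfold}. This is an infinitesimal gauge transformation of $c^0+w$, so the first term vanishes. Moreover, $\dd^*(w\times\xi)=\eta\times\xi-\sum_\mu w_\mu\times D_\mu\xi$, and $\eta\cdot(\eta\times\xi)=0$. Since $\zeta_\mu=F^0_{\mu4}$, we get
\[
\big((\eta,\beta),\Lambda\xi\big)=\sum_\mu(\eta,w_\mu\times D_\mu\xi)_2+\beta\int_B\sum_\mu w_\mu\cdot(F^0_{\mu4}\times\xi)\le C\|w\|_H\,\|(\eta,\beta)\|\,\|\Lambda\xi\|,
\]
where we used \eqref{bracket}. We let $\Lambda\xi\to(\eta,\beta)$ and choose $\delta<1/C$.
\end{proof}

\subsubsection{Newton--Kantorovich approach}
\begin{theorem}\label{th:NK}
Assume \eqref{coer}. For all sufficiently small $\lambda>0$, there is a $\rho$-equivariant solution of charge $k$ which is gauge equivalent to $c^0+w$, with $\|w\|_H\le C\lambda^{1/4}$.
\end{theorem}
\begin{proof}
By \eqref{bog}, $J(v)=\frac12\|\mathcal R(v)\|^2$, where
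\[
\mathcal R(v)\bydef\Big(\sqrt2(\dd w+w\wedge w)^+,\ \tfrac{\sqrt\lambda}2\big(|\Phi_\lambda+v_4|^2-1\big),\ \dd^*w,\ \ell(w)\Big).
\]
Expand $\mathcal R(v)=\mathcal R_0+(\mathbb L+\mathcal R_1)v+\mathcal R_2(v,v)$, with
\[
\mathbb Lv\bydef\big(\sqrt2(\dd v)^+,\ \sqrt\lambda\,\Phi_\lambda\cdot v_4,\ \dd^*v,\ \ell(v)\big).
\]
By \eqref{bracket}, \eqref{res} and \eqref{L4}, the norms on $X_\lambda$ satisfy $\|\mathcal R_0\|+\|\mathcal R_1\|\le C\lambda^{1/4}$ and $\|\mathbb L\|+\|\mathcal R_2\|\le C$. By \eqref{coer}, $\|\mathbb Lv\|^2\ge\alpha\|v\|_\lambda^2$. Hence $J''(0)=\mathbb L^*\mathbb L+O(\lambda^{1/4})\ge\alpha/2$ for small $\lambda$. It follows that, for $\|v\|_\lambda\le1$,
\[
\|J''(0)^{-1}J'(0)\|_\lambda\le\mathcal Y\bydef C\lambda^{1/4},\qquad\|J''(0)^{-1}(J''(v)-J''(0))\|\le\mathcal Z\|v\|_\lambda,
\]
with $\mathcal Z$ independent of $\lambda$. When $2\mathcal Y\le1$ and $4\mathcal Y\mathcal Z\le1$, the map $\mathbb T(v)\bydef v-J''(0)^{-1}J'(v)$ is a contraction of the closed ball of radius $2\mathcal Y$ in $X_\lambda$. Its fixed point solves \eqref{unfold}, and $\|w\|_H\le C\lambda^{1/4}$.

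For small $\lambda$, the unfolding parameters vanish by Lemma \ref{lem:unfold}. Then $c^0+w$ is a weak solution by Lemma \ref{lem:avg}, and Lemma \ref{lem:reg} makes it smooth and $\rho$-equivariant. Its charge is $k$, because the last integral in \eqref{charge} is the same as for $c^0$.
\end{proof}

\subsection{When $\lambda$ is arbitrary and $\G$ constrains the charge}
The next theorem holds for any $\rho$. It is useful when equivariance rules out small charges, as in Theorem \ref{th:ico}.

\begin{theorem}\label{th:min}
Let $\lambda>0$. Suppose that there is a smooth map $\nu:S^2\to S^2$ with $\nu\circ g=\rho(g)\nu$ for all $g\in\G$. Then there is a $\rho$-equivariant solution.
\end{theorem}
\begin{proof}
Extend $\nu$ to be homogeneous of degree zero. The configuration $\Phi=\kappa(|x|)\nu$, $A_i=-\kappa(|x|)\,\nu\times\partial_i\nu$ is $\rho$-equivariant. For $|x|\ge2$, it satisfies $|\Phi|=1$, $D\Phi=0$ and $|F|\le C|x|^{-2}$, so its energy $E_*$ is finite.

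We minimize the energy on $B_R$ over the $\rho$-symmetric configurations in $H^1(B_R)$, with no boundary condition. This class is preserved by gauge transformations in $H^2(B_R)$ with $s(0)=I_3$. It is also closed under weak limits of sequences, because the $h_g$ are then bounded in $H^2$, which embeds compactly in $C^0$. By (U), composed with constant rotations, there is a minimizing sequence with $A$ bounded in $H^1$. The potential term bounds $\Phi$ in $L^4$, and so $\partial_i\Phi=D_i\Phi-A_i\times\Phi$ is bounded in $L^2$. By weak lower semicontinuity, there is a minimizer $c_R$, of energy at most $E_*$.

By Lemma \ref{lem:avg}, $c_R$ is a weak solution. By Lemma \ref{lem:reg}, we may take it smooth and $\rho$-equivariant, with local $C^l$ bounds independent of $R$. A subsequence converges as $R\to\infty$ to a $\rho$-equivariant smooth solution of \eqref{ymh} with energy at most $E_*$. Finally, $|\Phi|\to1$ by (D).
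\end{proof}

\subsection{When the translations along an axis remain}
We return to Section \ref{sec:half}. A minimizing sequence may now split into pieces which drift apart along the axis. The bound required in this case is
\begin{equation}\label{bind}
I_{m_1+m_2}<I_{m_1}+I_{m_2}\qquad\text{whenever $m_1,m_2\neq0$ and $I_{m_1}$, $I_{m_2}$ are attained.}
\end{equation}

\begin{lemma}\label{lem:split}
Let $m\ne0$. There are $u^1,\dots,u^P\in\X$ with $m(u^i)\ne0$, $\sum_im(u^i)=m$ and $\sum_iI(u^i)\le I_m$.
\end{lemma}
\begin{proof}
We first note a compactness property. Given $u\in\X$, Hardy's inequality shows that $\|f\|_{H^{-1}(\Pi)}^2\le C\int rf^2$. Solve $\Delta b-b=f$ with $b\in H^1_0(\Pi)$. The field $(-\partial_zb,\ \partial_rb-\int_1^rb)$ has curl $f$, so it is gauge equivalent to $a$, and its local $H^1$ norms are controlled by $I(u)$. Hence a sequence of bounded energy has a subsequence which, after gauge changes, converges weakly in $H^1_\loc(\Pi)$. The integrals of $e$ and $\tilde e$ over compact sets are lower semicontinuous, so the limit lies in $\X$. By \eqref{omega}, $\omega$ converges in the sense of distributions.

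Let $(u_j)$ be a minimizing sequence for $I_m$. By Lemma \ref{lem:wind} and \eqref{Wbound}, there is $\varepsilon_1>0$ with the following property: if $\int_l^{l+1}\varepsilon_j\le\varepsilon_1$, then $\operatorname{dist}(M_j,\Z)\le\frac18$ on all of $[l,l+1]$. The number of $l\in\Z$ for which this hypothesis fails is bounded in $j$. Along a subsequence, the corresponding intervals lie within a fixed distance $K$ of points $z_j^1<\dots<z_j^P$, whose mutual distances tend to infinity. On each of the $P+1$ components of the complement of $\bigcup_i[z_j^i-K,z_j^i+K]$, the continuous function $M_j$ stays within $\frac18$ of a single integer. These integers are bounded, so we may assume that they do not depend on $j$. Denote them, from left to right, by $L_0=0,L_1,\dots,L_P=m$.

Let $u^i$ be a weak limit of the translates $u_j(r,z+z^i_j)$. Then $\sum_iI(u^i)\le I_m$. For $T>K$, set $\chi(z)\bydef1-\kappa(|z|-T)$. For large $j$, the number
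\[
\frac1\pi\int_\Pi\chi(z-z_j^i)\,\omega_j=-\int_\R\chi'(t-z^i_j)M_j(t)\,dt
\]
is within $\frac14$ of $L_i-L_{i-1}$. By \eqref{Wbound}, the regions $r<\delta$ and $r>1/\delta$ contribute $O(\delta)$ to the left side, uniformly in $j$. We may thus let $j\to\infty$ and then $T\to\infty$. Since $m(u^i)$ is an integer, it equals $L_i-L_{i-1}$. It remains to discard the $u^i$ with $m(u^i)=0$.
\end{proof}

\begin{theorem}\label{th:cc}
If \eqref{bind} holds, then $I_m$ is attained for every $m\in\Z$.
\end{theorem}
\begin{proof}
Suppose not. Since $I_m\ge|m|/C$, we can choose an unattained $I_m$ of least value, and $m\ne0$. Lemma \ref{lem:split} gives nonzero integers with $\sum_{i\le P}m_i=m$ and $\sum_{i\le P}I_{m_i}\le I_m$. Here $P\ge2$, as otherwise $u^1$ would attain $I_m$. Among all such decompositions with $P\ge2$, take one with $P$ minimal. Each $I_{m_i}$ is smaller than $I_m$, hence attained. Replace $m_1,m_2$ by their sum, and drop this sum if it is zero. By \eqref{bind}, we obtain a shorter decomposition of $m$ whose total is strictly less than $I_m$. By minimality it has a single term, and so $I_m<I_m$, a contradiction.
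\end{proof}

\section{Establishing the bounds}\label{sec:bounds}

\subsection{The coercivity bound}
Let a point of $N_k$ be fixed by $\G$, and represent it by $c^0$ in radial gauge. Then $g^*c^0=\rho(g)\cdot c^0$ for a constant $\rho(g)$. This constant is unique, because $k\ne0$ forces the values of $\Phi^0$ to span $\R^3$. Hence $\rho$ is a homomorphism, and $c^0$ is $\rho$-equivariant.

\begin{lemma}\label{lem:coer}
If $c^0$ represents an isolated fixed point of $\G$ in $N_k$, then \eqref{coer} holds.
\end{lemma}
\begin{proof}
Let $\mathcal Q(v)\bydef2\|(\dd v)^+\|_2^2+\|\dd^*v\|_2^2$. We first show that $v\in H_\G$ and $\mathcal Q(v)=0$ imply $v\in\R\zeta$. For $R$ large, the $\R^4$-valued function $y\bydef\kappa(|x|/R)\,\hat\Phi^0\cdot v$ belongs to $L^6$. Let $\mathcal D$ be the elliptic constant coefficient operator obtained by replacing $D_\mu$ by $\partial_\mu$ in $((\dd\,\cdot)^+,\dd^*)$. Outside a ball, $|\mathcal Dy|\le C|D\hat\Phi^0||v^\perp|$, with $D\hat\Phi^0\in L^3$ and $v^\perp\in L^2$. So $\mathcal Dy\in L^{6/5}$. The fundamental solution of $\mathcal D$ is $O(|x|^{-2})$. The Hardy--Littlewood--Sobolev inequality and Liouville's theorem therefore give $y\in L^2$, and thus $v\in L^2$. By (M), $v$ defines a $\G$-invariant tangent vector to $N_k$. A smooth action of a finite group is linearizable near a fixed point, so this vector is zero. That is, $v\in\R\zeta$.

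Next, the quadratic terms of \eqref{bog} and an integration by parts give
\[
\mathcal Q(v)=\|\dd v\|_2^2+\|\dd^*v\|_2^2+2(F^0,v\wedge v)_2=\|v\|_H^2+4(F^0,v\wedge v)_2 .
\]
Suppose that $v_j\in H_\G$, $\|v_j\|_H=1$ and $\mathcal Q(v_j)+\ell(v_j)^2\to0$. Any weak limit $v$ satisfies $\mathcal Q(v)=\ell(v)=0$, so $v=0$ because $\ell(\zeta)\ne0$. Hence $v_j\to0$ in $L^4_\loc$. By \eqref{bracket}, $v_j\wedge v_j$ is bounded in $L^2$, so it tends weakly to zero. This gives $\mathcal Q(v_j)\to1$, a contradiction.
\end{proof}

The following count is the one used in \cite{HMS}. We denote by $\mathsf T,\mathsf O,\mathsf Y$ the tetrahedral, octahedral and icosahedral rotation groups.

\begin{lemma}\label{lem:fixed}
The fixed set of $\G$ in $N_k$ is finite and nonempty when $(\G,k)$ is $(\mathsf T,3)$, $(\mathsf O,4)$, $(\mathsf O,5)$ or $(\mathsf Y,7)$, and when $\G$ is dihedral of order $2j$ with $j>k\ge1$.
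\end{lemma}
\begin{proof}
By (J), a fixed point corresponds to a plane of binary forms of degree $k$ without common root, invariant under the double cover of $\G$, together with an invariant Hermitian product up to scale. By Schur's lemma, an irreducible plane carries exactly one such product. In the four Platonic cases, the space of forms is the sum of two inequivalent irreducible representations, of dimensions $2+2$, $2+3$, $2+4$ and $2+6$ respectively. The fixed set is thus finite, and \cite{HMS} lists a symmetric rational map in each case. In the dihedral case, the monomials $z_1^lz_2^{k-l}$ are eigenvectors of the cyclic subgroup with distinct eigenvalues. The only invariant plane without common root is therefore spanned by $z_1^k$ and $z_2^k$, and it is irreducible.
\end{proof}

\subsection{The binding inequality}\label{sec:bind}
Far from its core, an axial minimizer is described by one real function $p$, up to exponentially small terms. We show that $n-p$ is bounded below by a power of $|x|$. We then glue two minimizers by taking the minimum of their functions $p$.

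\begin{lemma}\label{lem:far}
Let $u$ attain $I_m$, with $m\ne0$. Then $f,D\phi\in L^1(\Pi)$. In a suitable gauge, with $\psi=p+iq$, we have $\phi>0$ for large $|x|$, and there
\begin{gather}
1-\phi+|\nabla\phi|+|a|+|f|+\frac{|q|+|D\psi-\nabla p|}r\le Ce^{-\gamma|x|},\label{far1}\\
|\nabla p|\le\frac{Cr}{|x|^2},\qquad n-|p|\ge\frac{r^2}{C|x|^3}.\label{far2}
\end{gather}
On the two ends of the axis, $p$ takes constant values $p_\pm\in\{n,-n\}$, and $p_+=(-1)^mp_-$. The charge of the associated solution satisfies $|k|=\frac12|p_+-p_-|$.
\end{lemma}
\begin{proof}
We apply (D) to the solution given by Lemma \ref{lem:axis}. In terms of $u$, the quantities $f$, $D\phi$ and $(1+|x|)^2r^{-1}D\psi$ are bounded. Moreover, $1-|\phi|$, $D\phi$, $f\phi$, $r^{-1}\im\bar\phi\psi$ and $r^{-1}\im\bar\phi D\psi$ decay exponentially. The exterior of a large half-disc in $\Pi$ is simply connected, so we can make $\phi$ positive there. Since $D\psi=(\nabla p+aq)+i(\nabla q-ap)$, we obtain \eqref{far1} and the first bound in \eqref{far2}. In particular, $p$ extends continuously to the two ends of the axis, where $|p|=n$.

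The Euler--Lagrange equation for $\psi$ is $rD\cdot(r^{-1}D\psi)=i\phi\im(\bar\phi\psi)$. It shows that $V\bydef(n^2-|\psi|^2)/r^2\ge0$ satisfies
\[
-\Big(\partial_r^2+\frac3r\partial_r+\partial_z^2\Big)V=\frac2{r^2}\Big(|D\psi|^2+(\im\bar\phi\psi)^2\Big)\ge0 .
\]
Viewing $r$ as the radial variable of $\R^4$, the function $V$ is nonnegative and superharmonic on $\R^5$ minus a line. A line is polar, so $V$ extends to a superharmonic function on $\R^5$. If $V\equiv0$, then $D\psi=0$ and $|\psi|=n$. This gives $f=0$, and $m=0$ by Lemma \ref{lem:wind}, which is excluded. Hence $V>0$, and comparison with $|x|^{-3}$ gives $V\ge|x|^{-3}/C$ for $|x|\ge1$. This proves the second bound in \eqref{far2}.

Fix $R$ large. On the segment $r=\delta$, $|z|\le R$, we have $D_z\psi=O(\delta)$, so
\[
\psi(\delta,R)=\psi(\delta,-R)\exp\Big(i\int_{-R}^Ra_z(\delta,z)\,dz\Big)+O(\delta).
\]
By Stokes' formula and \eqref{far1}, the integral equals $-\int_{\{r>\delta,\,|z|<R\}}f+O(e^{-\gamma R/2})$. Letting $\delta\to0$ and then $R\to\infty$, we get $p_+=e^{-i\pi m}p_-$. Finally, $\hat\Phi\cdot F_A=(dp+qa)\wedge d\theta$ for large $|x|$, and \eqref{charge} gives $4\pi|k|=2\pi|p_+-p_-|$.
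\end{proof}

\begin{lemma}\label{lem:bind}
Inequality \eqref{bind} holds.
\end{lemma}
\begin{proof}
Let $u$ be as in Lemma \ref{lem:far}. For $T$ large, set $\chi\bydef1-\kappa(|x|-T+2)$ and
\[
u^T\bydef\big(\chi a,\ 1-\chi(1-\phi),\ p+i\chi q\big).
\]
Then $u^T=u$ for $|x|\le T-1$, and $u^T=(0,1,p)$ for $|x|\ge T$. The covariant derivative of its last component is
\[
\nabla p+\chi^2aq+i\big(\chi(\nabla q-ap)+q\nabla\chi\big)=\nabla p+O(re^{-\gamma|x|}).
\]
By \eqref{far1} and \eqref{far2}, the energy densities of $u$ and $u^T$ both equal $r^{-1}|\nabla p|^2+O(re^{-\gamma|x|})$ for $|x|\ge T-1$. The cutoff increases $n^2-|\psi|^2$ by at most $q^2$, so $u^T\in\X$. The integrals of $e$ and of $f$ change by $O(e^{-\gamma T/2})$. By Lemma \ref{lem:wind}, for large $T$,
\begin{equation}\label{cost}
m(u^T)=m,\qquad I(u^T)\le I_m+Ce^{-\gamma T/2}.
\end{equation}

Now let $u_1,u_2$ attain $I_{m_1},I_{m_2}$. Changing the sign of $\psi$ preserves $I$ and $m$. We may therefore assume that $p_1=n$ on the upper end of the axis, and that $p_2=n$ on the lower end. We translate $u_2$ and $u_2^T$ upwards by $T^2$. Let $\Pi_1,\Pi_2$ be the half-discs of radius $T$ centered at $z=0$ and $z=T^2$, and let $\Pi_0$ be the rest of $\Pi$. Define
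\[
u_*\bydef u_1^T\text{ on }\Pi_1,\qquad u_*\bydef u_2^T\text{ on }\Pi_2,\qquad u_*\bydef\big(0,1,\min(p_1,p_2)\big)\text{ on }\Pi_0 .
\]
On the half-circle bounding $\Pi_1$, the two bounds in \eqref{far2} give, for large $T$,
\[
n-p_2\le Cr^2T^{-4}\le C^{-1}r^2T^{-3}\le n-p_1 .
\]
So $\min(p_1,p_2)=p_1$ there, and likewise $\min(p_1,p_2)=p_2$ on the half-circle bounding $\Pi_2$. The traces match, hence $u_*\in\X$. The integrals of $f$ add, hence $m(u_*)=m_1+m_2$.

Since $|\nabla\min(p_1,p_2)|^2+|\nabla\max(p_1,p_2)|^2=|\nabla p_1|^2+|\nabla p_2|^2$ almost everywhere,
\[
I(u_*)\le I(u_1^T)+I(u_2^T)-\int_{\Pi_0}\frac1r|\nabla\max(p_1,p_2)|^2 .
\]
For $|z-T^2/2|\le1$, the function $n-\max(p_1,p_2)$ vanishes at $r=0$, and it is at least $T^{-6}/C$ at $r=1$ by \eqref{far2}. By Cauchy--Schwarz, the last integral is at least $T^{-12}/C$. Together with \eqref{cost}, this gives
\[
I_{m_1+m_2}\le I_{m_1}+I_{m_2}+Ce^{-\gamma T/2}-C^{-1}T^{-12},
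\]
and we conclude by taking $T$ large.
\end{proof}

\section{Proofs of existence of symmetric monopoles}\label{sec:results}

\subsection{Solutions with finite symmetry groups}
\begin{lemma}\label{lem:finite}
A solution with $|k|\ge2$ which is equivariant under $\mathsf T$, $\mathsf O$ or $\mathsf Y$ is not invariant, up to gauge, under any one-parameter group of Euclidean motions.
\end{lemma}
\begin{proof}
The zero set of $\Phi$ is compact and nonempty. Every symmetry fixes the center of its smallest enclosing ball, and this center must be the origin. In radial gauge, a rotation $g$ is a symmetry exactly when $g^*c=\rho(g)\cdot c$ for a unique constant $\rho(g)$. Such rotations form a closed group containing a copy of $\mathsf T$, and $\rho$ is a continuous homomorphism on it. If this group is infinite, it is $SO(3)$. Then $\rho$ is trivial or inner, and $|k|\le1$ (cf. \cite{WG}).
\end{proof}

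\begin{theorem}[\bf The dihedral and Platonic monopoles]\label{th:small}
Let $c^0$ represent an isolated fixed point in $N_k$ of a finite group $\G\subset SO(3)$. There is $\lambda_0>0$ such that, for $0<\lambda<\lambda_0$, \eqref{ymh} has a $\G$-equivariant solution of charge $k$, gauge equivalent to $c^0+w$ with $\|w\|_H\le C\lambda^{1/4}$. This applies to every $k\ge1$ with $\G$ dihedral of order $2j>2k$. It also applies to $(\G,k)=(\mathsf T,3)$, $(\mathsf O,4)$, $(\mathsf O,5)$ and $(\mathsf Y,7)$, and these four solutions have no continuous symmetry.
\end{theorem}
\begin{proof}
Combine Theorem \ref{th:NK} with Lemmas \ref{lem:coer}, \ref{lem:fixed} and \ref{lem:finite}.
\end{proof}

\begin{theorem}[\bf The icosahedral monopole]\label{th:ico}
For every $\lambda>0$, \eqref{ymh} has a $\mathsf Y$-equivariant solution of charge $|k|\ge7$. It has no continuous symmetry.
\end{theorem}
\begin{proof}
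Let $c^0$ be the Bogomolny monopole for $(\mathsf Y,7)$, let $\rho$ be its homomorphism, and let $\nu$ be the restriction of $\hat\Phi^0$ to a large sphere. If $\rho$ were trivial, $\deg\nu=7$ would be a multiple of $60$. Since $\mathsf Y$ is simple, $\rho$ is injective. Theorem \ref{th:min} gives a $\rho$-equivariant solution, whose charge $k$ is the degree of an equivariant map $\nu':S^2\to S^2$.

Let $g\in\mathsf Y$ have order $j\in\{2,3,5\}$, with fixed points $\pm x_0\in S^2$. Both $\nu(x_0)$ and $\nu'(x_0)$ lie on the axis of $\rho(g)$, and some element of $\mathsf Y$ exchanges $x_0$ and $-x_0$. Hence $\nu'$ agrees at both points with $\nu$, or at both points with $-\nu$. We can deform $\nu'$, equivariantly under $g$, so that the agreement extends to the $j$ meridians of one orbit. The $j$ lunes between these meridians then contribute the same integer to the difference of the degrees. Thus $k\equiv\pm7\pmod j$. So $k$ is prime to $6$ and $k\equiv\pm2\pmod5$, which forces $|k|\ge7$. Lemma \ref{lem:finite} concludes the proof.
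\end{proof}

\subsection{Solutions with axial symmetry}
\begin{theorem}[\bf Infinitely many solutions of every charge]\label{th:main}
Let $\lambda>0$. For all integers $n,m\ge1$, \eqref{ymh} has an axially symmetric solution with winding numbers $(n,m)$. Its charge is $n$ if $m$ is odd and $0$ if $m$ is even, and its energy is at least $m/C(n,\lambda)$. In particular, for every $k\in\Z$ there are solutions of charge $k$ with arbitrarily large energy. Infinitely many of them are distinct modulo gauge transformations and Euclidean motions.
\end{theorem}
\begin{proof}
By Theorem \ref{th:cc} and Lemma \ref{lem:bind}, $I_m$ is attained. Lemma \ref{lem:axis} gives a solution of energy $\pi I_m$, which is at least $m/C$ by Lemma \ref{lem:Im}. By Lemma \ref{lem:far}, its charge is $\pm n$ for odd $m$ and $0$ for even $m$. Replacing $\phi$ by $-\phi$ preserves $m$ and reverses the charge. For the last claims, take $n=|k|$ and $m$ odd when $k\ne0$, and take $n=1$ and $m$ even when $k=0$.
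\end{proof}

\section{Conclusion}
We have shown that, for every positive Higgs coupling, each magnetic charge carries infinitely many finite energy solutions, and that some solutions have only a finite symmetry group.

Several questions remain. We have not located the zeros of $\Phi$, so Theorem \ref{th:main} does not say whether a given minimizer is a chain or a system of rings, nor that it coincides with a branch computed in \cite{KKS}. We have not determined the exact charge in Theorem \ref{th:ico}, and the threshold $\lambda_0$ in Theorem \ref{th:small} is not explicit. A computer-assisted version of Section \ref{sec:NK}, in the spirit of \cite{BC}, could follow the Platonic solutions to prescribed values of $\lambda$.

\appendix
\section{Regularity of the solutions}

\subsection{Proof of Lemma \ref{lem:reg}}\label{app:reg}
By H\"older's inequality, the first part of (U) applies on every ball compactly contained in $\Omega$ whose radius is below some $r_0(E_*)$. In that gauge, $A$ is bounded in $H^1$. So is $\Phi$, because the potential term bounds it in $L^4$. The equations become $\Delta c=\mathcal N(c,\nabla c)$, where $\mathcal N$ is a polynomial with $|\mathcal N|\le C(|c||\nabla c|+|c|^3+|c|)$. Thus $\Delta c\in L^{3/2}$, so $c\in W^{1,3}_\loc$, and then $\Delta c\in L^t_\loc$ for all $t<3$. Iterating, $c$ is smooth with interior bounds. In particular, $|\Phi|$ and all covariant derivatives of $F$ are bounded, in terms of $E_*$ and $\lambda$, at distance at least one from $\partial\Omega$.

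The transition maps between these local gauges are smooth by \eqref{gauge}. They define a smooth bundle over $\Omega$, which is trivial. This gives a global smooth gauge, which we make radial and normalize by $s(0)=I_3$. In radial gauge, $A_j(x)=\int_0^1t\sum_ix_iF_{ij}(tx)\,dt$, and the $C^l$ bounds follow by induction on $l$. Finally, if $c$ is $\rho$-symmetric, then $(s\circ g)h_gs^{-1}$ maps $s\cdot c$ to $g^*(s\cdot c)$. Both are in radial gauge, so this map is constant, equal to its value $\rho(g)$ at the origin. \qed

\subsection{Proof of Lemma \ref{lem:axis}}\label{app:axis}
Perturb $u$ by an element of $C_c^\infty(\Pi)$, and then project $\phi$ and $\psi$ radially onto the discs of radii $1$ and $n$. The projection does not increase any term of $e$. The result lies in $\X$ and differs from $u$ on a compact set, so it has the same winding number. Hence $u$ is a critical point of $I$. In a gauge with $\operatorname{div}a=0$, it solves an elliptic system and is smooth on $\Pi$.

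Away from the axis, the configurations \eqref{ansatz} are exactly those fixed by a linear action of $O(2)$ which preserves the energy. Rotations act by pullback. The reflection $\theta\mapsto-\theta$ acts by pullback, followed by the constant gauge transformation $\operatorname{diag}(-1,-1,1)$ and by $\Phi\mapsto-\Phi$.Averaging test functions over $O(2)$, as in Lemma \ref{lem:avg}, shows that \eqref{ansatz} solves \eqref{ymh} away from the axis.

It remains to remove the axis. General results of this type are in \cite{SS}, and we give a direct argument. Choose a gauge with $a_r=0$, and a sequence $\delta\to0$ with $\delta\int_\R\tilde e(\delta,z)\,dz\to0$. Setting $b(z)\bydef n-|\psi(\delta,z)|$, we have
\[
\int_\R|D_z\psi(\delta,z)|^2+\delta^{-2}b^2\,dz\to0 .
\]
In particular, $b\to0$ uniformly. After a gauge change depending only on $z$, we have $\psi(\delta,z)=n-b(z)$, and so $\int_\R(b')^2+a_z(\delta,z)^2+\delta^{-2}b^2\,dz\to0$. For $r<\delta$, we replace $\psi$ and $a_z$ by
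\[
n-\kappa(2r/\delta)\,b(z)\qquad\text{and}\qquad\kappa(2r/\delta)\,a_z(\delta,z).
\]
The integral of $rf^2+r^{-1}|D\psi|^2$ over $r<\delta$ is then bounded by a constant times the last integral. Near the axis, the new connection is $ne_1\,d\theta$, where $e_1$ corresponds to $1\in\mathbb C$. The gauge transformation $\exp(n\theta[e_1])$ makes it zero there, and is single valued because $n$ is an integer. We obtain locally Lipschitz connections on $\R^3$, with curvatures bounded in $L^2$, which are gauge equivalent to $A$ on $r>\delta$.

By (U), after gauge transformations, a subsequence converges weakly to some $A'\in H^1_\loc(\R^3)$. By \eqref{gauge}, the maps relating these connections to $A$ are locally bounded in $H^2$ away from the axis. A limit $s$ of these maps sends $A$ to $A'$. The field $\Phi'\bydef s\Phi$ is bounded, and its gradient is locally square integrable up to the axis. Since a line has zero $H^1$ capacity in $\R^3$, we get $\Phi'\in H^1_\loc(\R^3)$, and test functions vanishing near the axis are dense. Therefore $(A',\Phi')$ is a finite energy weak solution on $\R^3$. Lemma \ref{lem:reg} and (D) complete the proof. \qed

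\end{document}
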